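# Colouring $K_t$-minor-free graphs from lists of size $3.62\,t$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $K_t$-minor-free graph has list chromatic number at most $\big(\frac{5+\sqrt5}{2}+o(1)\big)t$, which is less than $3.62t$ for large $t$. The best previous bounds were $219t$ for list colouring and $200t$ for ordinary colouring, and Steiner showed that lists of size $(2-o(1))t$ can be necessary. For graphs with clique number $o(\log t/\log\log t)$ we prove the asymptotically sharp bound $(1+o(1))t$. In particular, Hadwiger's conjecture holds asymptotically, even for list colouring, for $K_r$-free graphs with $r$ fixed.

## 1. Introduction

Write $\chi$, $\chi_f$, $\operatorname{ch}$ and $\omega$ for the chromatic, fractional chromatic, list chromatic and clique numbers. Hadwiger conjectured that $K_t$-minor-free graphs satisfy $\chi\le t-1$. Woodall [22] conjectured that $K_{s,t}$-minor-free graphs satisfy $\operatorname{ch}\le s+t-1$. Both conjectures are false, and the question is now how large the colouring parameters can be.

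**Lower bounds.** Steiner [19] disproved Woodall's conjecture. Improving on Barát, Joret and Wood [2], he also constructed $K_t$-minor-free graphs with $\operatorname{ch}\ge(2-o(1))t$ [18]. OpenAI [14] disproved Hadwiger's conjecture, and Ryan refined that construction to give $\chi\ge(3/2-\varepsilon)t$ for arbitrarily large $t$ (see [16]).

**Upper bounds.** Reed and Seymour [17] proved $\chi_f\le2(t-1)$. Building on Delcourt and Postle [4] and Liu and Luo [11], Norin and Steiner [13] proved $\chi=O(t)$. OpenAI [15] proved $\operatorname{ch}=O(t)$, and Gu and Xu [8] gave a shorter proof. The best known constants are due to Postle and Wood [16]:
$$\chi\le200(t-1),\qquad \operatorname{ch}\le219(t-1).$$

We prove a bound within a factor $1.81$ of Steiner's lower bound. Throughout, $\varphi=(1+\sqrt5)/2$, so $\varphi^2=\varphi+1=2.618\ldots$

**Theorem 1.** *For every $\varepsilon>0$ and all sufficiently large $t$, every $K_t$-minor-free graph $G$ satisfies*
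$$\chi(G)\le\operatorname{ch}(G)\le(1+\varphi^2+\varepsilon)t.$$

When the clique number is small, we determine the constant.

**Theorem 2.** *For every $\varepsilon>0$ there is $c>0$ such that, for all sufficiently large $t$, every $K_t$-minor-free graph $G$ with $\omega(G)\le c\log t/\log\log t$ satisfies $\operatorname{ch}(G)\le(1+\varepsilon)t$.*

This is sharp: $K_{t-2,N}$ has no $K_t$ minor, and its list chromatic number is $t-1$ for large $N$. Delcourt and Postle [4] proved $\chi\le Ct$ for $K_r$-free graphs and large $t$, with an absolute constant $C$. To our knowledge, Theorem 2 is new even for ordinary colouring of triangle-free graphs.

**Theorem 3.** *For all $\varepsilon,A>0$ and all sufficiently large $t$, every $K_t$-minor-free graph $G$ with maximum degree at most $t\log^At$ satisfies $\operatorname{ch}(G)\le(\varphi^2+\varepsilon)t$.*

This improves the bound $\chi\le(4+\varepsilon)t$ proved in [13] for graphs with at most $t(\log t)^{1/2-\varepsilon}$ vertices.

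Theorem 1 shows that Woodall's conjecture holds up to a factor $3.62$ when $s+t$ is large. By Steiner's reduction [20], it also gives $\chi\le(5+\sqrt5+o(1))t$ for graphs with no odd $K_t$ minor. Our bounds require $t$ to be large, whereas those of [16] hold for every $t$.

**Method.** We use neither the Delcourt–Postle reduction nor any earlier linear bound. There are four steps.

1. If a sparse random induced subgraph has a good fractional colouring, then the whole graph has a proportionally good list colouring (Section 3).
2. Large fractional chromatic number forces a *ladder*, which is a clique minor with additional contacts (Section 4).
3. A small ladder in a random sample lifts to a proportionally large clique minor in the whole graph (Section 5). This bounds the fractional chromatic number of samples when the order and degrees are moderate (Section 6).
4. An arbitrary graph can be coloured one moderate piece at a time, at a cost of $(1+o(1))t$ extra colours (Section 7).

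Fractional colourings were rounded by other methods in [11, 13]. Independent copies of a random set were used to build minors in [15, 16], with a constant-factor loss. Our rounding and lifting steps lose only a factor $1+o(1)$.

## 2. Conventions and tools

Graphs are finite and simple, and logarithms are natural unless a base is shown. We always take $t$ sufficiently large in terms of all fixed parameters, and implicit constants may depend on those parameters. A graph is *medium* if it has at most $\exp(\log^3t)$ vertices. A *$q$-sample* of a set includes each element independently with probability $q$.

For $\kappa\ge1$, linear programming duality shows that the following are equivalent:

- $\chi_f(H)\le\kappa$;
- some random independent set contains each vertex with probability exactly $1/\kappa$;
- for every weighting $w\ge0$, some independent set has weight at least $w(V(H))/\kappa$.

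We use the Chernoff–Hoeffding bounds, the symmetric Lovász Local Lemma, and the following results.

**(T1)** (Kostochka [9], Thomason [21].) An $n$-vertex $K_t$-minor-free graph has $O(nt\sqrt{\log t})$ edges, and hence at most $nt\log t$ edges.

**(T2)** (Norin and Postle [12].) There is an absolute constant $C$ such that every $K_t$-minor-free bipartite graph with sides $B,D$ has at most
$$Ct\sqrt{\log t}\sqrt{|B||D|}+(t-2)(|B|+|D|)$$
edges.

**(T3)** (Conroy and Filtser [3, Theorem 1], applied to balls of radius one.) There is an absolute constant $C$ such that, for $R\ge C$, every $K_t$-minor-free graph has a random vertex partition with the following properties. Vertices in the same part are at distance at most $R$ in the graph. Each closed neighbourhood lies in a single part with probability at least $1-C(\log t)/R$.

**(T4)** (Talagrand's inequality [1, Theorem 7.7.1].) Let $X$ be a function of independent trials that changes by at most $1$ when one trial changes. Suppose that whenever $X\ge b$, this is certified by the outcomes of at most $r$ trials. Then for $s>0$,
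$$\Pr(X\ge b)\Pr(X\le b-s)\le e^{-s^2/(4r)}.$$

## 3. A rounding theorem

This section does not involve minors.

**Theorem 4.** *Fix $\varepsilon,\gamma\in(0,1)$ and let $n$ be sufficiently large. Let $H$ have at most $n$ vertices, let $1/n\le q\le\log^{-4}n$, and let $\kappa\ge\log^2n$. Let $U$ include each vertex $v$ independently with probability $q_v\in[\gamma q,q]$. If*
$$\Pr\big(\chi_f(H[U])>\kappa\big)\le q^2,$$
*then $H$ is $L$-colourable whenever $|L(v)|\ge(1+\varepsilon)\kappa/q_v$ for every $v$.*

*Proof.* Set
$$\eta=\frac{\varepsilon}{100},\quad s=\lceil\log^2n\rceil,\quad g=\Big\lceil\frac1{\eta\gamma qs}\Big\rceil,\quad \beta=\frac1{sg},\quad r=\Big(1+\frac\varepsilon2\Big)\beta .$$
Then $\log^2n\le g\le n$ and $\eta\gamma q/2\le\beta\le\eta\gamma q$.

Partition the colours randomly into $sg$ *batches*. By Chernoff's bound, we can fix a partition in which every $L(v)$ has at least $(1-\eta)(1+\varepsilon)\beta\kappa/q_v$ colours in every batch. Arrange the batches into $g$ *groups* of $s$ batches.

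**Step 1: one batch.** Sample $U$. If $\chi_f(H[U])>\kappa$, put $R=\emptyset$. Otherwise, independently for each colour $c$ of the batch, choose an independent set $I_c\subseteq U$ containing each vertex of $U$ with probability $1/\kappa$. Let $R$ consist of the vertices $v$ lying in some $I_c$ with $c\in L(v)$. Then $H[R]$ is $L$-colourable using this batch.

With $x=(1-\eta)(1+\varepsilon)\beta/q_v\le2\eta$, we have
$$\Pr(v\in R)\ge(q_v-q^2)(1-e^{-x})\ge(1-\eta)^3(1+\varepsilon)\beta\ge r.$$
After deleting vertices from $R$ independently with suitable probabilities, we have, for every vertex $v$ and set $S$,
$$\Pr(v\in R)=r,\qquad\Pr(S\subseteq R)\le q^{|S|}.\tag{1}$$

**Step 2: conditional probabilities are usually small.** Fix any ordering $v_1,v_2,\ldots$ of $V(H)$, and define the random variables
$$p_{v_i}=\Pr\big(v_i\in R\mid R\cap\{v_1,\ldots,v_{i-1}\}\big).$$
Each has mean $r$. By (1), the entropy of $R\cap\{v_1,\ldots,v_j\}$ is at least $jr\log(1/q)$. By the chain rule, it is at most $\sum_{i\le j}\mathbb E[p_{v_i}\log(e/p_{v_i})]$. Hence
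$$\sum_{i\le j}\mathbb E\big[p_{v_i}\log(p_{v_i}/r)\big]\le jr\big(1+\log(q/r)\big).$$
Since $y\log(y/r)\ge-r$ for $y\ge0$, for every $M>1$ we obtain
$$(\log M)\sum_{i\le j}\mathbb E\big[p_{v_i}\mathbf 1_{p_{v_i}>Mr}\big]\le jr\big(2+\log(q/r)\big).$$
Put $\tilde p_v=p_v\mathbf 1_{p_v\le Mr}$. As $q/r\le2/(\eta\gamma)$, we can choose $M=M(\varepsilon,\gamma)$ so that
$$\sum_{i\le j}\mathbb E\tilde p_{v_i}\ge(1-\eta)jr\qquad\text{for all }j.\tag{2}$$

**Step 3: one group.** We claim that for every group and every weighting $w\ge0$ there are numbers $a_v\in[0,1]$ such that:

(a) $\sum_vw(v)a_v\ge(1-\eta)\sum_vw(v)$;

(b) a random set including each $v$ independently with probability $\pi_v=sr\max\{a_v-2\eta,0\}$ is $L$-colourable using this group with probability at least $1-n^{-2}$.

Order the vertices by non-increasing weight. Let $R_1,\ldots,R_s$ be mutually independent random sets given by Step 1, one for each batch of the group. Define $p_{b,v}$ and $\tilde p_{b,v}$ for $R_b$ as in Step 2, and put
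$$a_v=\frac1{sr}\sum_b\mathbb E\tilde p_{b,v}.$$
Then (a) follows from (2) by partial summation.

For fixed $v$, the variables $\tilde p_{b,v}$ are independent and lie in $[0,Mr]$. By Hoeffding's inequality, outside an event of probability at most $n\exp(-2\eta^2s/M^2)\le n^{-2}$, we have $\sum_b\tilde p_{b,v}\ge sr(a_v-\eta)$ for all $v$. Since $sr\le\eta$, this implies
$$P_v:=1-\prod_b(1-p_{b,v})\ge\pi_v\qquad\text{for all }v.$$
Here $P_v$ is the conditional probability that $v\in\bigcup_bR_b$, given the memberships of all earlier vertices in all the $R_b$.

We can therefore generate the $R_b$ vertex by vertex using independent uniform variables $\xi_v\in[0,1]$. Put $v$ in the union exactly when $\xi_v\le P_v$, and use further randomness to decide which $R_b$ contain it. With probability at least $1-n^{-2}$, the set $\{v:\xi_v\le\pi_v\}$ lies in the colourable set $\bigcup_bR_b$. This proves (b).

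**Step 4: all groups.** We use multiplicative weights. For $k=1,\ldots,g$, apply Step 3 to group $k$ with
$$w_k(v)=\exp\Big(-\eta\sum_{i<k}a_v^i\Big),$$
obtaining numbers $a_v^k$ and $\pi_v^k$. By (a) and the inequality $e^{-\eta a}\le1-\eta a+\eta^2$, each round multiplies the total weight by at most $1-\eta+2\eta^2$. Thus every $v$ satisfies
$$\sum_ka_v^k\ge(1-2\eta)g-\frac{\log n}{\eta}\ge(1-3\eta)g.$$
Consequently $\sum_k\pi_v^k\ge(1+\varepsilon/2)(1-5\eta)\ge1$.

Assign the vertices independently to groups, sending $v$ to group $k$ with probability at most $\pi_v^k$. By (b), with probability at least $1-gn^{-2}>0$, every group can colour the vertices assigned to it. Different groups use disjoint sets of colours. ∎

## 4. Ladders and fractional colouring

A *ladder of order $m$* consists of pairwise disjoint nonempty connected vertex sets
$$X_1,\ldots,X_m,\{z_1\},\ldots,\{z_m\}$$
such that $X_i$ is adjacent to both $X_j$ and $z_j$ whenever $i<j$. The pairs $(X_i,z_i)$ are its *rungs*. Every subsequence of the rungs is again a ladder. Let $\lambda(G)$ be the largest order of a ladder in $G$.

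**Lemma 5.** *Let $c_0,\ldots,c_k$ be positive reals with $k\ge1$ and $c_k\ge c_0$. There are $j\in\{1,\ldots,k\}$ and a set $Y\subseteq\{1,\ldots,j\}$ with no two consecutive elements such that*
$$\sum_{i=0}^jc_i\le\varphi^2\sum_{i\in Y}c_i.$$

*Proof.* Let $d_j$ be the minimum of $\sum_{i=0}^jc_i-\varphi^2\sum_{i\in Y}c_i$ over such sets $Y$. Put $d_0=e_0=c_0$ and $e_{j+1}=d_j+c_{j+1}$. Distinguishing whether $j+1\in Y$ gives
$$d_{j+1}=\min\{d_j+c_{j+1},\ e_j-\varphi c_{j+1}\}.$$
Hence $\varphi d_{j+1}\le(\varphi-1)(d_j+c_{j+1})+(e_j-\varphi c_{j+1})$, and so
$$\varphi d_{j+1}+e_{j+1}\le\varphi d_j+e_j\le\cdots\le\varphi^2c_0.$$
Suppose that $d_1,\ldots,d_k$ are all positive. Then $\varphi c_{j+1}<e_j$ for $0\le j<k$, so $e_{j+1}<d_j+e_j/\varphi\le\varphi c_0$. Also $e_0\le\varphi c_0$. Thus $\varphi c_k<e_{k-1}\le\varphi c_0$, a contradiction. ∎

The next proof adapts the method of Duchet and Meyniel [5] and of Reed and Seymour [17].

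**Lemma 6.** *Every graph $G$ with $n\ge1$ vertices satisfies $\chi_f(G)\le\varphi^2\lambda(G)+2+\log_\varphi n$.*

*Proof.* Write $\lambda=\lambda(G)$. Let $w\ge0$ be a weighting, scaled to have maximum $n$, and let $\alpha$ be the largest weight of an independent set. Delete the vertices of weight less than $1$. Their total weight is at most $\alpha$.

We maintain a partition of the remaining vertices into connected *pieces*, a set $Z$, and a set $R$ of unprocessed vertices. Each piece $X$ has a leader $p(X)\in X$, a partner $z(X)\in Z$, an independent subset $Y(X)$, and a colour in $\{1,\ldots,\lambda\}$. Each component of $G[R]$ is either unmarked or marked by a vertex of $Z$. The invariants are:

(a) Adjacent pieces have different colours, and each piece satisfies $w(X)+\varphi\,w(p(X))\le\varphi^2w(Y(X))$.

(b) For each component $D$ of $G[R]$, the pieces adjacent to $D$, in order of creation, form a ladder with their partners.

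(c) If $D$ is marked by $z$, then $z$ is adjacent to every piece adjacent to $D$, and is the partner of none of them.

Initially all vertices are in $R$ and all components are unmarked. While $R\neq\emptyset$, choose a component $D$ of $G[R]$ and a heaviest vertex $p$ of $D$. Perform the first applicable operation.

1. *Some piece $X$ adjacent to $D$ is not adjacent to $p$.* Take a shortest path $v_0\ldots v_k$ in $D$ from a neighbour of $X$ to $v_k=p$. It is induced, $k\ge1$, and only $v_0$ has a neighbour in $X$. Apply Lemma 5 to its weights. Add $v_0,\ldots,v_j$ to $X$, and add $\{v_i:i\in Y\}$ to $Y(X)$. The components of what remains of $D$ inherit its mark, if it has one.
2. *$D$ is unmarked.* Move $p$ to $Z$, and mark all components of $D-p$ by $p$.
3. *$D$ is marked by $z$.* Create the piece $X=Y(X)=\{p\}$ with leader $p$ and partner $z$. Leave the components of $D-p$ unmarked. By (b) and (c), the old pieces adjacent to $D$, followed by $X$, form a ladder with their partners. So there are fewer than $\lambda$ of these old pieces, and we give $X$ a colour used by none of them.

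In operation 1, the added vertices can be adjacent only to pieces adjacent to $D$. By (b), no new adjacency between pieces arises. In every operation, each old piece adjacent to a new component was adjacent to $D$, and the other components are unaffected. Hence the invariants are preserved.

At the end, call $z\in Z$ *paid* if $z=z(X)$ for some piece with $w(z)\le\varphi\,w(p(X))$. The sets $Y(X)$ of any one colour have an independent union. By (a), the pieces and the paid vertices therefore have total weight at most $\varphi^2\lambda\alpha$.

Let $z$ be unpaid, and let $z'$ be a neighbour of $z$ that entered $Z$ later. Just after $z$ entered $Z$, the component containing $z'$ was marked by $z$. When $z'$ entered $Z$, its component was unmarked. In between, operation 3 must have created a piece $X$ with $z(X)=z$ and $w(p(X))\ge w(z')$. Thus $w(z')<w(z)/\varphi$.

It follows that the unpaid vertices with a given value of $\lfloor\log_\varphi w\rfloor$ form an independent set. The unpaid vertices therefore have total weight at most $(1+\log_\varphi n)\alpha$. Adding the three contributions proves the lemma. ∎

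## 5. Lifting a ladder from a sample

**Lemma 7.** *Fix $\varepsilon\in(0,1)$ and $A>0$. Let $G$ be a medium $K_t$-minor-free graph, let $K\le\log^At$ be a positive integer, and let $U$ be a $(1/K)$-sample of $V(G)$. With probability at least $1-\exp(-t^{0.9})$, every subgraph $H$ of $G[U]$ with at most $t\log^At$ vertices satisfies $\lambda(H)\le(1+\varepsilon)t/K$.*

The proof describes adjacency requirements by small samples, as in the clique tester of Goldreich, Goldwasser and Ron [7].

*Proof.* A *cell* is a nonempty connected set of at most $t^{0.01}$ vertices of $G$. There are at most $\exp(t^{0.011})$ cells. Two cells *touch* if they intersect or are adjacent. Otherwise they *miss* each other.

A *$\delta$-net* for a nonempty family $\mathcal P$ of cells is a subfamily $\mathcal N$ such that every cell touching all members of $\mathcal N$ misses at most $\delta|\mathcal P|$ members of $\mathcal P$. For $\delta\in(0,1)$, there is a $\delta$-net of size at most $t^{0.02}/\delta$. Indeed, sample $\lfloor t^{0.02}/\delta\rfloor$ members independently and take a union bound over all cells.

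**Systems.** Put
$$g=\lceil4/\varepsilon\rceil,\qquad k=\Big\lceil\frac{(1+\varepsilon/2)t}{gK}\Big\rceil,\qquad s=\lceil t^{0.98}\rceil=o(k).$$
Let $F$ be the graph with vertices $x_1,\ldots,x_g,y_1,\ldots,y_g$, edges $x_ix_j$ for $i\ne j$, and edges $x_iy_j$ for $i\le j$. An *$m$-system* consists of families $\mathcal P_a$, for $a\in V(F)$, of $m$ cells each. All $2gm$ cells must be pairwise disjoint, and every cell of $\mathcal P_a$ must touch every cell of $\mathcal P_b$ whenever $ab\in E(F)$.

Suppose that some $H$ as in the statement has a ladder of order greater than $(1+\varepsilon)t/K$. Only $o(t/K)$ of its sets $X_i$ are too large to be cells. From the other rungs, form $g+1$ consecutive blocks of $k$ rungs. Assign the sets $X$ of block $i$ to $x_i$, and the singletons of block $i+1$ to $y_i$. This is a $k$-system. So it suffices to show that $U$ contains a $k$-system with probability at most $\exp(-t^{0.9})$.

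**Constraints.** A *constraint* $\mathcal T$ consists of a family $\mathcal T_a$ of at most $t^{0.88}$ cells for each $a\in V(F)$. There are at most $\exp(t^{0.9})$ constraints. A system *obeys* $\mathcal T$ if every cell of $\mathcal P_a$ touches every cell of $\mathcal T_b$ whenever $ab\in E(F)$. Let $\nu_{\mathcal T}(S)$ be the largest $m$ such that $S$ contains an $m$-system obeying $\mathcal T$.

Adding or deleting one vertex changes $\nu_{\mathcal T}$ by at most $1$. The event $\nu_{\mathcal T}\ge k-s$ is certified by at most $2gt^{1.01}$ vertices. By (T4),
$$\Pr\big(\nu_{\mathcal T}(U)\ge k-s\big)\,\Pr\big(\nu_{\mathcal T}(U)\le k-2s\big)\le\exp(-2t^{0.92}).$$
Call $\mathcal T$ *likely* if the first factor exceeds $\exp(-t^{0.92})$. In that case the second factor is at most $\exp(-t^{0.92})$.

Each part of a uniformly random partition of $V(G)$ into $K$ labelled parts is distributed as $U$. By a union bound, we can fix a partition $U_1,\ldots,U_K$ such that
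$$\nu_{\mathcal T}(U_j)\ge k-2s\quad\text{for every }j\text{ and every likely }\mathcal T.\tag{3}$$
By another union bound, with probability at least $1-\exp(-t^{0.9})$,
$$\text{every }\mathcal T\text{ with }\nu_{\mathcal T}(U)\ge k-s\text{ is likely.}\tag{4}$$
Suppose that $U$ satisfies (4) and contains a $k$-system $\mathcal P^0$. We find a $K_t$ minor in $G$.

**Copying the system.** Let $\mathcal T^0_a$ be a $t^{-0.85}$-net for $\mathcal P^0_a$ of size at most $t^{0.87}$. For $j=1,\ldots,K$ we construct a $(k-2s)$-system $\mathcal P^j$ in $U_j$ obeying $\mathcal T^0\cup\cdots\cup\mathcal T^{j-1}$. We then let $\mathcal T^j_a$ be a $t^{-0.75}$-net for $\mathcal P^j_a$ of size at most $t^{0.77}$.

To see that step $j$ is possible, note that $\mathcal T=\mathcal T^0\cup\cdots\cup\mathcal T^{j-1}$ is a constraint, and that $\mathcal P^0$ obeys $\mathcal T^0$. Let $1\le i<j$ and $ab\in E(F)$. Each cell of $\mathcal T^i_b$ touches all members of $\mathcal T^0_a$, so it misses at most $t^{-0.85}k$ cells of $\mathcal P^0_a$. Thus at most
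$$2gK\,t^{0.77}\,t^{-0.85}k\le s$$
cells of each $\mathcal P^0_a$ violate $\mathcal T$. Hence $\nu_{\mathcal T}(U)\ge k-s$, and (4) and (3) supply $\mathcal P^j$.

Put $\mathcal Q_a=\bigcup_{j=1}^K\mathcal P^j_a$. All these cells are pairwise disjoint, and $|\mathcal Q_a|\le t$. For $ab\in E(F)$, cells of $\mathcal Q_a$ and $\mathcal Q_b$ from the same system touch. If $i<j$, a cell of $\mathcal P^j_a$ misses at most a $t^{-0.75}$ fraction of $\mathcal P^i_b$, and likewise with $a,b$ exchanged. So at most $t^{1.25}$ pairs in $\mathcal Q_a\times\mathcal Q_b$ miss.

Delete from each $\mathcal Q_a$ the $O(t^{0.95})$ cells that miss more than $t^{0.3}$ cells of some $\mathcal Q_b$ with $ab\in E(F)$. Trim the families to a common size
$$N=(1+\varepsilon/2-o(1))t/g.$$

**Completing the minor.** For each $i$, choose a uniformly random bijection $\pi_i:\mathcal Q_{x_i}\to\mathcal Q_{y_i}$. Consider the $gN$ disjoint sets $X\cup\pi_i(X)$. They are connected and pairwise adjacent unless one of the following defects occurs.

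- A cell $X\in\mathcal Q_{x_i}$ misses $\pi_i(X)$. The expected number of these defects is at most $gt^{0.3}$.
- For $i<j$, a cell $X\in\mathcal Q_{x_i}$ misses both $X'\in\mathcal Q_{x_j}$ and $\pi_j(X')$. For fixed $X$ and $j$, the expected number of such $X'$ is at most $t^{0.6}/N$.
- For distinct $X,X'\in\mathcal Q_{x_i}$, the cell $X$ misses $\pi_i(X')$ and $X'$ misses $\pi_i(X)$. For fixed $X,X'$, this has probability at most $t^{0.6}/(N(N-1))$.

Some choice of bijections therefore has $O(t^{0.6})$ defects. Deleting one set for each defect leaves a clique minor of order $gN-O(t^{0.6})\ge t$, a contradiction. ∎

## 6. Fractional colouring of samples

Lemmas 6 and 7 control the small subgraphs of a sample. We now show that, when degrees are moderate, these control the whole sample. For related results on minors in graphs without sparse cuts, see [10].

**Lemma 8.** *Fix $A\ge3$ and put $h=\log^At$. Let $G$ be a medium $K_t$-minor-free graph with $n$ vertices and maximum degree at most $th$. Then $V(G)$ can be partitioned into parts of size at most $th^{70}$, with at most $tn/h$ edges between different parts.*

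*Proof.* It suffices to show that if $n>th^{70}$, then some nonempty set $S$ with $|S|\le n/2$ has at most $t|S|/h^3$ edges leaving it. We can then cut recursively and charge each cut to its smaller side. Each vertex is charged at most $\log_2n\le2h$ times, which gives the required total.

Suppose there is no such $S$. Then the average degree $d$ is at least $t/h^3$. Moreover, every $S$ with $|S|\le n/2$ has at least $|S|/h^4$ neighbours, where we count only neighbours outside $S$.

**Claim.** *If $|Z|\le n/h^{20}$, then some ball of radius $h^6$ in $G-Z$ contains all but at most $3n/h^{16}$ vertices of $G$.*

Call a subset of $V(G)\setminus Z$ *big* if it has more than $2n/h^{16}$ vertices. Every big $S$ with $|S|\le n/2$ has more than $|S|/(2h^4)$ neighbours in $G-Z$. As $\log n\le h$, more than $n/2$ vertices lie within distance $O(h^5)$ of any big set in $G-Z$. So any two big sets are at distance $O(h^5)$ in $G-Z$.

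Let $S_0\subseteq V(G)\setminus Z$ be a largest set of size at most $n/2$ with at most $|S_0|/(2h^4)$ neighbours in $G-Z$. It may be empty, and it is not big. By maximality, every nonempty set $S$ of size at most $n/3$ in $G-Z-S_0$ has more than $|S|/(2h^4)$ neighbours in that graph. Hence $G-Z$ has a big ball of radius $O(h^5)$. The vertices of $G-Z$ at distance more than $h^6$ from its centre cannot form a big set. This proves the claim.

Put
$$s=\lceil h^{32}\rceil,\qquad T=\Big\lfloor\frac n{sh^{27}}\Big\rfloor,\qquad m=sT,\qquad p=\frac mn\ge\frac1{2h^{27}}.$$
Choose $m$ independent uniformly random vertices, called *terminals*, in $T$ groups of $s$. Terminals are counted with multiplicity.

We build disjoint connected sets $X_1,\ldots,X_T$. Before revealing group $i$, apply the claim to $Z=X_1\cup\cdots\cup X_{i-1}$ to obtain a ball $B_i$. Let $X_i$ consist of its centre and shortest paths in $G-Z$ from the centre to the terminals of group $i$ that lie in $B_i$. The other terminals of group $i$ are *lost*. The claim always applies, because $|Z|\le2mh^6\le n/h^{20}$. The expected number of lost terminals is at most $3m/h^{16}$.

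For two fixed groups, let $Y$ count the adjacent pairs consisting of one terminal from each. Call the groups *linked* if $Y\ge1$. We have $\mathbb EY=s^2d/n$ and
$$\mathbb E[Y(Y-1)]\le\frac{s^2th}{n}\,\mathbb EY\le\mathbb EY.$$
Thus $\Pr(Y\ge1)\ge\mathbb EY-\mathbb E\binom Y2\ge s^2d/(2n)$. The expected number of linked pairs of groups is therefore at least $mpt/(5h^3)$.

By Chernoff's bound, with probability at least $1-n^{-2}$, every vertex is adjacent to at most $2pth$ terminals. If groups $i,j$ are linked but $X_i,X_j$ are not adjacent, then the link uses a lost terminal. The expected number of such pairs is at most $6mpt/h^{15}+1$.

In some outcome, contracting the $X_i$ therefore gives a minor with $T$ vertices and at least
$$\frac{mpt}{6h^3}\ge\frac{Tth^2}{12}$$
edges. This contradicts (T1). ∎

**Lemma 9.** *For fixed $\varepsilon\in(0,1)$ and $A\ge1$ there is $A'$ with the following property. Let $H$ be a medium $K_t$-minor-free graph with maximum degree at most $t\log^At$, and let $\kappa\ge t/\log^At$. If every subgraph of $H$ with at most $t\log^{A'}t$ vertices has $\chi_f\le\kappa$, then $\chi_f(H)\le(1+\varepsilon)\kappa$.*

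*Proof.* Put $Q=\log^{2A+1}t$, $m=\lceil3/\varepsilon\rceil$ and $A'=70m(2A+1)$. Let $w$ be a weighting of total weight $W$. We may assume all weights are positive.

Delete the vertices for which $\lfloor\log_Qw(v)\rfloor$ lies in one residue class modulo $m$, chosen so that the deleted weight is at most $W/m$. The other vertices fall into *bands*. Weights in one band differ by a factor less than $Q^{m-1}$, and weights in different bands differ by a factor greater than $Q$.

Partition each band using Lemma 8 with $h=Q^m$. Let $E'$ be the set of edges between different parts. Counting edges between bands and within bands separately gives
$$\sum_{uv\in E'}\min\{w(u),w(v)\}\le\frac{t\log^At}{Q}W+\frac tQW=o(\kappa W).$$

Independently in each part, choose an independent set containing each vertex with probability $1/\kappa$. For every edge of $E'$ with both ends chosen, delete a lighter end. The result is an independent set of expected weight at least
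$$\Big(1-\frac1m-o(1)\Big)\frac W\kappa\ge\frac{W}{(1+\varepsilon)\kappa}.\qquad∎$$

**Proposition 10.** *For fixed $\varepsilon\in(0,1)$ and $A\ge1$ there is $c>0$ with the following property. Let $G$ be a medium $K_t$-minor-free graph with maximum degree at most $t\log^At$. Let $K\le\log^At$ be a positive integer, and let $U$ be a $(1/K)$-sample of $V(G)$.*

*(a) With probability at least $1-\exp(-t^{0.9})$, we have $\chi_f(G[U])\le(\varphi^2+\varepsilon)t/K$.*

*(b) If $\omega(G)\le c\log t/\log\log t$, then always $\chi_f(G[U])\le\varepsilon t/K$.*

*Proof.* Put $\eta=\varepsilon/10$, and take $A'\ge A$ from Lemma 9 for the parameters $\eta$ and $A+1$. Call a subgraph *small* if it has at most $t\log^{A'}t$ vertices.

By Lemmas 6 and 7, with the probability stated in (a), every small subgraph of $G[U]$ has
$$\chi_f\le\varphi^2(1+\eta)t/K+O(\log t)\le(\varphi^2+3\eta)t/K.$$
Lemma 9 gives (a).

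For (b), put $a=\lceil\log^{A'+A+1}t\rceil$ and $\omega=\omega(G)$. If $c$ is small enough, the Erdős–Szekeres bound on Ramsey numbers gives
$$R(\omega+1,a)\le\binom{\omega+a-1}{\omega}\le a^\omega\le\sqrt t.$$
By repeatedly removing independent sets of size $a$, we can colour every small subgraph with at most $(t\log^{A'}t)/a+\sqrt t\le\eta t/K$ colours. Apply Lemma 9 again. ∎

## 7. Colouring arbitrary graphs

We first arrange the vertices in levels. The idea of treating about $t$ neighbours separately comes from the defective colouring theorem of Edwards, Kang, Kim, Oum and Seymour [6].

**Lemma 11.** *For fixed $\varepsilon>0$ and $J\in\mathbb N$ there is $A$ such that every $K_t$-minor-free graph $G$ has a function $f:V(G)\to\mathbb Z$ for which every vertex $v$ has*

*(i) at most $(1+\varepsilon)t$ neighbours $u$ with $f(u)\ge f(v)+2$, and*

*(ii) at most $t\log^At$ neighbours $u$ with $f(u)\ge f(v)-J$.*

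*Proof.* For $B\subseteq V(G)$, let $D$ be the set of vertices outside $B$ with more than $(1+\varepsilon)t$ neighbours in $B$. By (T2),
$$\varepsilon|D|\le C\sqrt{|B||D|\log t}+|B|,$$
so $|D|=O(|B|\log t)$. Hence at most $|B|\log^2t$ vertices of $G$ have more than $(1+\varepsilon)t$ neighbours in $B$.

Put $\Lambda=3\log^2t$ and $\Delta=6\Lambda^{J+1}t\log t$. We prove (ii) with the bound $\Delta$. Start with $f=0$. While some vertex $v$ violates (i) or (ii), increase $f(v)$ by one. We must show that this process stops.

At any time, let $V_i=\{v:f(v)\ge i\}$ for $i\in\mathbb Z$. These sets only grow. When a vertex entered $V_i$ with $i\ge1$, it had more than $(1+\varepsilon)t$ neighbours in $V_{i+1}$, or degree more than $\Delta$ in $G[V_{i-J-1}]$. By the first paragraph and (T1),
$$|V_i|\le\tfrac13\Lambda|V_{i+1}|+\tfrac13\Lambda^{-J-1}|V_{i-J-1}|\qquad(i\ge1).$$
The finite sum $\Phi=\sum_{i\ge1}\Lambda^i|V_i|$ therefore satisfies $\Phi\le\Phi/3+(\Phi+2|V(G)|)/3$. So $\Phi\le2|V(G)|$ at all times. Each step increases $\Phi$ by at least one, and hence the process stops. ∎

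**Lemma 12.** *Fix $A,J\ge1$ and put $m=\lceil\log^3t\rceil$. Every $K_t$-minor-free graph $H$ with maximum degree at most $t\log^At$ has a finite multiset of vertex sets, each of size $\exp(O(\log^2t))$, with the following properties. Every vertex $v$ lies in between $m/2$ and $2m$ of the sets. At most $m/J$ of the sets containing $v$ fail to contain $N_H[v]$.*

*Proof.* Apply (T3) with $R=O(\log t)$ large enough that each closed neighbourhood is split with probability at most $1/(2J)$. Balls of radius $R$ in $H$ have $\exp(O(\log^2t))$ vertices, and hence so do the parts.

Let $x_S$ be the probability that $S$ is a part. Independently for each $S$, take a Poisson number of copies of $S$ with mean $mx_S$. The number of chosen sets containing $v$ is Poisson with mean $m$. The number containing $v$ but not $N_H[v]$ is Poisson with mean at most $m/(2J)$. So the conclusion fails at $v$ with probability $\exp(-\Omega(m))$.

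The failure events at $u$ and $v$ involve a common variable only if $u$ and $v$ are at distance at most $R$. The Local Lemma completes the proof. ∎

### Proof of Theorems 1–3

Fix $\varepsilon\in(0,1/10)$. Put $\sigma=\varphi^2$ for Theorems 1 and 3, and $\sigma=0$ for Theorem 2. Define
$$k=\Big\lceil\frac{(1+\varepsilon)(\sigma+\varepsilon)}{1-2\varepsilon}\,t+\varepsilon t\Big\rceil=(\sigma+O(\varepsilon))t.$$
We show that lists of size at least $k+(1+\varepsilon)t$ suffice in Theorems 1 and 2, and that lists of size $k$ suffice in Theorem 3. Since $\varepsilon$ is arbitrary, this proves the theorems.

**The schedule.** Put
$$J=\Big\lceil\frac6\varepsilon\log\frac1\varepsilon\Big\rceil,\qquad m=\lceil\log^3t\rceil,\qquad\theta=\frac{\varepsilon}{3m}.$$
Take $f$ and $A$ from Lemma 11. For Theorem 3, take instead $f=0$ and the given $A$. We may assume $A\ge17$. For Theorem 2, take $c$ from Proposition 10.

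For $\tau\in\mathbb Z$, let $G_\tau$ be the subgraph induced by $\{v:\tau\le f(v)<\tau+J\}$. Its maximum degree is at most $t\log^At$. Apply Lemma 12 to each nonempty $G_\tau$. List all the resulting sets as $C_1,C_2,\ldots$, where $C_i$ comes from $G_{\tau_i}$ and $\tau_1\ge\tau_2\ge\cdots$. Each vertex lies in between $Jm/2$ and $2Jm$ of these sets.

Call $v\in C_i$ *inner in $C_i$* if $f(v)>\tau_i$ and $C_i$ contains all neighbours of $v$ in $G_{\tau_i}$. A vertex fails to be inner in at most $2m+J(m/J)=3m$ of the sets containing it.

If $C_i$ is the $j$th set containing $v$, put
$$\pi_{v,i}=\theta(1-\theta)^{j-1}\in[\theta e^{-J},\theta].$$
For fixed $v$, the sum of these numbers is at most $1$ and at least $1-e^{-\theta Jm/2}\ge1-\varepsilon$. Their sum $s_v$ over the sets in which $v$ is inner therefore lies in $[1-2\varepsilon,1]$.

**Assigning the vertices.** Independently, assign each vertex $v$ to one of the sets $C_i$ in which it is inner, with probability
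$$p_{v,i}=\pi_{v,i}/s_v\in[\theta e^{-J},2\theta].$$
Let $W_i$ be the set of vertices assigned to $C_i$. Put
$$K=\lceil\log^{16}t\rceil,\qquad\kappa=\frac{(\sigma+\varepsilon)t}{K},\qquad q_{v,i}=\frac1{Kp_{v,i}},\qquad q=\frac{e^J}{K\theta}=\Theta(\log^{-13}t).$$
Then $q_{v,i}\in[\gamma q,q]$, where $\gamma=e^{-J}/2$.

Let $U_i$ include each $v\in W_i$ independently with probability $q_{v,i}$. Call $W_i$ *good* if
$$\Pr\big(\chi_f(G[U_i])>\kappa\mid W_i\big)\le q^2.$$
Unconditionally, $U_i$ is a $(1/K)$-sample of the inner vertices of $C_i$. By Proposition 10 and Markov's inequality, $W_i$ fails to be good with probability at most $q^{-2}\exp(-t^{0.9})$.

This event depends only on the assignments of vertices in $C_i$. It therefore shares variables with at most $2Jm|C_i|=\exp(O(\log^2t))$ other such events. By the Local Lemma, we can fix an assignment in which every $W_i$ is good. Theorem 4, with $n=\lfloor\exp(\log^3t)\rfloor$, now shows that
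$$G[W_i]\text{ is colourable from any lists of sizes at least }(1+\varepsilon)(\sigma+\varepsilon)t\,p_{v,i}.\tag{5}$$

**Colouring.** We maintain current lists $L(v)$. For $i=1,2,\ldots$, do the following.

1. For each $v$ whose first set is $C_i$, trim $L(v)$ to exactly $k$ colours.
2. Choose a set $P_i$ of colours such that $\big||L(v)\cap P_i|-\theta|L(v)|\big|\le t^{2/3}$ for every $v\in C_i$.
3. Colour $G[W_i]$ from the lists $L(v)\cap P_i$.
4. Remove $P_i$ from the list of every vertex of $C_i$.
5. For each $u\in W_i$, remove the colour of $u$ from the lists of its uncoloured neighbours outside $C_i$.

Steps 4 and 5 ensure that the resulting colouring is proper. It remains to check that steps 1–3 are always possible.

Suppose that step 5 removes the colour of $u\in W_i$ from $L(v)$. Since $u$ is inner in $C_i$ and $v\notin C_i$, we have $v\notin V(G_{\tau_i})$. If $f(v)\ge\tau_i+J$, then every set containing $v$ precedes $C_i$, so $v$ would already be coloured. Hence
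$$f(v)\le\tau_i-1\le f(u)-2,$$
and every set containing $v$ comes after $C_i$.

Thus step 5 affects $v$ only before its first set. By Lemma 11(i), it removes at most $(1+\varepsilon)t$ colours from $L(v)$ in total. When $f=0$, it removes none. So step 1 is possible.

At step 2, all vertices of $C_i$ have lists of size at most $k=O(t)$. A $\theta$-sample of the colours fails at a given vertex with probability $\exp(-\Omega(t^{1/3}))$. A union bound over $C_i$ shows that $P_i$ exists.

Finally, let $v\in W_i$, and let $C_i$ be its $j$th set, so that $j\le2Jm$. Since it was trimmed, $L(v)$ has been changed only by step 4. Its size is therefore within $(j-1)t^{2/3}$ of $(1-\theta)^{j-1}k$. As $\pi_{v,i}\ge\theta e^{-J}$ and $s_v\ge1-2\varepsilon$,
$$|L(v)\cap P_i|\ge\pi_{v,i}k-jt^{2/3}\ge\pi_{v,i}(k-\varepsilon t)\ge(1+\varepsilon)(\sigma+\varepsilon)t\,p_{v,i}.$$
By (5), step 3 is possible. The sets $W_i$ partition $V(G)$, so every vertex is eventually coloured. ∎

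**Remark.** The optimal asymptotic constant for general $K_t$-minor-free graphs remains undetermined. It now lies in $[2,\,3.619]$ for list colouring and in $[3/2,\,3.619]$ for ordinary colouring. The term $\varphi^2$ comes only from Lemma 6, so any improvement of that lemma's constant carries over to Theorems 1 and 3.
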